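\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proofof}[1]{\par\medskip\noindent{\it Proof of #1.}\ }{\qed\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Val}{\operatorname{Val}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}

\title{Prefix Spencer up to One Logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Spencer conjectured that every $\bA\in[-1,1]^{m\times n}$ has a coloring with prefix discrepancy $O(\sqrt m)$, however large $n$ is. We prove two results toward this conjecture.
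\begin{enumerate}
\item The prefix discrepancy is $O(\sqrt m\log m)$ for every $n$. To our knowledge, the best previous bound independent of $n$ was linear in $m$, as proved by B\'ar\'any and Grinberg in 1981. Our bound also holds for the Steinitz constant of $\ell_\infty^m$, and the method gives $O(D\sqrt{d\log d})$ in every $D$-smooth norm on $\R^d$.
\item The prefix discrepancy is $O(\sqrt m+\sqrt{\log m\log n})$. Hence the conjecture holds for $n\le\exp(m/\log m)$.
\end{enumerate}
The proofs are non-constructive, and the conjecture remains open for larger $n$.
\end{abstract}

\section{Introduction}

The \emph{prefix discrepancy} of vectors $v_1,\dots,v_n$ in a normed space is
\[
\min_{\bx\in\{\pm1\}^n}\ \max_{t\le n}\ \Big\|\sum_{i\le t}\bx(i)\,v_i\Big\|.
\]
For a matrix $\bA\in[-1,1]^{m\times n}$, the vectors are the columns and the norm is $\ell_\infty$. Spencer \cite{Spe85} showed that the last sum alone can be made $O(\sqrt m)$, which is tight for Hadamard matrices. He conjectured that the same bound holds for all prefixes at once, and proved this for $n=m$ \cite{Spe86}.

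The difficulty is the length of the sequence. For the last sum, linear algebra reduces $n$ to $m$, but no such reduction is known for prefixes. Cai, Chen, Shu, Wang and Zou \cite{CCSWZ} found a \emph{partial} coloring with prefix discrepancy $O(\sqrt m)$. Iterating it gives a full coloring with prefix discrepancy $O(\sqrt m\log\frac{O(n)}m)$. For very large $n$ this is worse than the bound $2m$ of B\'ar\'any and Grinberg \cite{BG81}. In this work we remove the dependence on $n$ at the cost of one logarithm of $m$.

\subsection{Our Results}

\begin{theorem}\label{thm:main}
Let $m\ge2$. Every $\bA\in[-1,1]^{m\times n}$ has prefix discrepancy
\[
O\Big(\sqrt m+\sqrt{\log m\cdot\min\{\log n,\ m\log m\}}\Big).
\]
In particular, it is $O(\sqrt m\log m)$ for every $n$, and $O(\sqrt m)$ for $n\le\exp(m/\log m)$.
\end{theorem}

The proof uses very little about $\ell_\infty$. Call a norm \emph{$D$-smooth} if
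\[
\|y+x\|^2+\|y-x\|^2\le2\|y\|^2+2D^2\|x\|^2\qquad\text{for all }x,y.
\]

\begin{theorem}\label{thm:smooth}
Let $d\ge2$. In a $D$-smooth norm on $\R^d$, every finite sequence of vectors of norm at most $1$ has prefix discrepancy $O(D\sqrt{d\log d})$.
\end{theorem}

For $2\le p<\infty$ the $\ell_p$ norm is $\sqrt{p-1}$-smooth \cite{BCL}, so the bound there is $O(\sqrt{pd\log d})$.

Chobanyan's transference principle \cite{Cho} says the following. If every ordering of a zero-sum family has prefix discrepancy at most $R$, then some ordering has all its unsigned partial sums of norm at most $R$. This gives new bounds for the Steinitz problem.

\begin{corollary}
Let $d\ge 2$. Any finite family in $[-1,1]^d$ with sum zero can be ordered so that every partial sum has $\ell_\infty$ norm $O(\sqrt d\log d)$. For a zero-sum family in the unit ball of a $D$-smooth norm, the bound is $O(D\sqrt{d\log d})$.
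\end{corollary}

\subsection{Related Works}

\paragraph{Bounds that depend on $n$.}
Banaszczyk \cite{Ban12} proved the bound $O(\sqrt{m\log n})$, and Bansal and Garg \cite{BG17} made it algorithmic. Altschuler and Tikhomirov \cite{AT} gave an online algorithm that achieves $O_\eta(\sqrt m)$ for $n\le\exp(c_\eta m/\log^{2+\eta}m)$, for any $\eta>0$. Theorem~\ref{thm:main} contains these bounds and that of \cite{CCSWZ} as existence statements, but it does not give an efficient algorithm.

\paragraph{Bounds independent of $n$.}
In every $d$-dimensional norm, the prefix discrepancy of unit-ball vectors is at most $2d$ \cite{BG81} and the Steinitz constant is at most $d$ \cite{GS80}. The closest work to ours is the recent proof by OpenAI \cite{OAI} of the optimal bound $O(\sqrt d)$ for both problems in $\ell_2$. It builds on the proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}. By comparing norms, it gives $O(d^{1-1/p})$ in $\ell_p$ for $p\ge2$, which is again linear at $p=\infty$. Theorem~\ref{thm:smooth} is weaker than \cite{OAI} for $p=2$ and stronger for every fixed $p>2$. Our proof does not use that theorem.

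\paragraph{Ideas taken from earlier work.}
Choosing signs through a backward recursion on convex sets is due to Banaszczyk \cite{Ban98,Ban12}. Lemma~\ref{lem:step} is a version of his step for convex functions; see Ercan \cite{Erc} for vector balancing in convex order. Stationary densities are used in online balancing \cite{LSS,AT}, and \cite{AT} uses a second-difference condition like our \eqref{eq:flat}. Dual weights and a decomposition into spectral scales also appear in \cite{OAI}, where they are applied to a linear filter. The steering in Claim~\ref{clm:run} is Blackwell's approachability argument \cite{Bla}.

\subsection{Discussion}

We do not prove the bound $O(\sqrt m)$ for all $n$. The remaining factor $\log m$ has two sources. One factor $\sqrt{\log m}$ comes from a union bound over $\mathrm{poly}(m)$ events at each of $m$ levels. The other comes from the smoothness of $\ell_\infty^m$.

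It is also open whether the coloring can be found in polynomial time. Finally, our method does not improve the bounds for the prefix Koml\'os problem, where Kintali proved a lower bound $\Omega(\sqrt{\log d})$ (see \cite{Hol}).

\paragraph{Organization.}
Section~\ref{sec:prelim} sets up a balancing game and Section~\ref{sec:overview} outlines the argument. Section~\ref{sec:main} proves the theorems from two main lemmas, which are proved in Sections~\ref{sec:prices} and~\ref{sec:schedule}.

\section{Preliminaries}\label{sec:prelim}

Logarithms are natural. Fix a norm $\|\cdot\|$ on $\R^d$ and vectors $v_1,\dots,v_n$ with $\|v_t\|\le1$. By John's theorem, fix a Euclidean norm $|\cdot|$ with $|y|\le\|y\|\le\sqrt d\,|y|$. An interval $(a,b]$ is the set $\{a+1,\dots,b\}$. For $q\ge1$ and a probability measure $\rho$, let
\[
\psi(y)=(1+\|y\|)^q,\qquad M_q(\rho)=\Big(\int\psi\,d\rho\Big)^{1/q}.
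\]
We identify measures with their densities. We also set
\[
P=(10d)^6,\qquad q_d=2\lceil100\,d\log P\rceil,
\]
so that $q_d=O(d\log 2d)$ and $q_d\le P/100$.

\paragraph{The balancing game.}
A state $y\in\R^d$ starts at $0$. In \emph{step} $t$, the player picks a control $c\in[-2,2]$. An adversary then picks $\xi_t\in\{\pm1\}$, and the state moves by $(c+\xi_t)v_t$. A strategy gives each decision of the player as a function of the earlier $\xi$'s. Let $R^*$ be the least $R$ such that some strategy keeps every state within norm $R$.

\begin{lemma}\label{lem:sign}
The prefix discrepancy of $v_1,\dots,v_n$ is at most $R^*$.
\end{lemma}
\begin{proof}
Let $K_t$ be the set of states of norm at most $R^*$ from which the player can stay within $R^*$ during steps $t+1,\dots,n$. Strategies can be averaged, so $K_t$ is convex. Also $0\in K_0$. If $y\in K_{t-1}$, then both points $y+(c\pm1)v_t$ lie in $K_t$ for some $|c|\le2$. The segment $[c-1,c+1]$ contains $1$ or $-1$, so $y+\bx(t)v_t\in K_t$ for some sign $\bx(t)$.
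\end{proof}

\section{Overview}\label{sec:overview}

\paragraph{A union bound.}
Let $\rho$ be a density that is spread out along every line parallel to $v_t$. We show that playing step $t$ optimally against a convex payoff does not increase the integral of that payoff against $\rho$. Summing over the steps gives $R^*\le(2n)^{1/q}M_q(\rho)$, which settles the case of moderate $n$. The main task is to replace the factor $n$ by $d^{O(d)}$.

\paragraph{Prices.}
An optimal dual solution of the game assigns a price $g_t(\delta)$ to moving the state by an arbitrary vector $\delta$ at time $t$. If the total price is small, such jumps do not change the value of the game by much. The dual solution also gives every step a mass, and the prices vary slowly when time is measured by mass.

\paragraph{Levels.}
Consider a stretch of time with $r$ expensive directions and $d-r$ cheap ones. Its vectors lie almost inside the cheap subspace. We cut the stretch into children, and the player jumps back to the same point after each child. That point is the mean of $\rho$ on a translate of the cheap subspace. All children then face the same problem, so we pay for their maximum instead of their sum.

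Each child leaks a little into the expensive directions, and the player steers these leaks so that they cancel. This costs a factor $\mathrm{poly}(d)$, and there are $d+1$ values of $r$.

\section{Prefix Spencer Problem}\label{sec:main}

Both theorems follow from one general statement.

\begin{theorem}\label{thm:general}
Let $\rho$ be an even, positive, continuous probability density on $\R^d$ with
\begin{equation}\label{eq:flat}
\rho(y+x)\,\rho(y-x)\ge\rho(y)^2e^{-\|x\|^2/400}\qquad\text{for all }x,y.
\end{equation}
Then the prefix discrepancy of $v_1,\dots,v_n$ is at most $e\,M_q(\rho)$, both for $q=\lceil\log 2n\rceil$ and for $q=q_d$.
\end{theorem}

For $\ell_\infty$ we use the following density, constructed in Section~\ref{sec:density}.

\begin{lemma}\label{lem:density}
For $m\ge2$ and the norm $\ell_\infty^m$, there is a density $\rho$ as in Theorem~\ref{thm:general} with $M_q(\rho)=O(\sqrt m+\sqrt{q\log m})$ for all $q\ge1$.
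\end{lemma}

\begin{proofof}{Theorems~\ref{thm:main} and~\ref{thm:smooth}}
Theorem~\ref{thm:main} is Theorem~\ref{thm:general} with the density of Lemma~\ref{lem:density}. For Theorem~\ref{thm:smooth}, take $\rho\propto e^{-U}$ with $U(y)=\|y\|^2/(800D^2)$. Smoothness gives \eqref{eq:flat}. Since $U$ is $2$-homogeneous, it has the Gamma law of shape $d/2$ under $\rho$. Hence $M_q(\rho)\le1+20D\sqrt{d+q}$ for even $q$, and we take $q=q_d$.
\end{proofof}

To prove Theorem~\ref{thm:general}, we add jumps to the game and shrink the range of the controls.

\begin{definition}
Fix seminorms $g_0,\dots,g_n$. A \emph{schedule} on $(a,b]$ consists of the steps $a+1,\dots,b$ in order, played with controls $|c|\le3/2$, with finitely many \emph{jumps} inserted.

A jump has a budget $\beta>0$ and a time $t\in[a,b]$, which means that it comes after step $t$ and before step $t+1$. At a jump the player adds any vector $\delta$ to the state and is charged $g_t(\delta)/\beta$. The \emph{budget} of the schedule is the sum of the budgets of its jumps.

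The \emph{cost} of a play is the maximum of all charges and of $1+\|y\|$ over the states $y$ reached after each step or jump.
\end{definition}

For a schedule $\cS$, a convex $F:\R^d\to[0,\infty)$ and an initial state $y$, let
\[
\Val_\cS[F](y)=\inf_{\text{strategy}}\ \max_{\xi}\ \big(F(\text{final state})+\text{cost}^q\big).
\]
The payoff is jointly convex in $y$ and the strategy. So $\Val_\cS[F]$ is finite, nonnegative and convex. We say that $\cS$ has \emph{weight $w$ for $\rho$} if, for every such $F$,
\begin{equation}\label{eq:weight}
\int\Val_\cS[F]\,d\rho\le\int F\,d\rho+w\,M_q(\rho)^q.
\end{equation}
Weights add under concatenation, because $\Val_{\cS_1\cS_2}[F]\le\Val_{\cS_1}[\Val_{\cS_2}[F]]$. By Jensen's inequality, the right side of \eqref{eq:weight} also bounds $\Val_\cS[F]$ at the mean of $\rho$.

\begin{lemma}\label{lem:step}
Let $\rho$ be a positive probability density with $\rho(y+sv_t)\rho(y-sv_t)\ge\rho(y)^2e^{-s^2/25}$ for all $y$ and $s$. Then the single step $t$ has weight $1$ for $\rho$.
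\end{lemma}

In the next lemma, $\mu(I)=\sum_{t\in I}\mu_t$, and $\mu(s,t)$ is the mass of the interval between $s$ and $t$, in either order.

\begin{lemma}[Prices]\label{lem:prices}
There are masses $\mu_1,\dots,\mu_n>0$ and seminorms $g_t(y)=|Q_ty|$ for $0\le t\le n$, with $Q_t$ positive semidefinite, such that:
\begin{enumerate}
\item[(a)] $g_{t-1}(v_t)\le\mu_t$ for $1\le t\le n$;
\item[(b)] $g_s(y)\le P\big(g_t(y)+\mu(s,t)|y|\big)$ for all $s,t,y$;
\item[(c)] if a schedule on $(0,n]$ has budget at most $\mu(0,n)/P^4$, and some strategy started at $0$ always has cost at most $R\le P$, then $R^*\le R$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Schedule]\label{lem:schedule}
Let $q=q_d$, and let $\mu_t,g_t$ satisfy (a) and (b). Then some schedule on $(0,n]$ has budget at most $\mu(0,n)/P^4$ and weight $P^{166d}$ for every $\rho$ as in Theorem~\ref{thm:general}.
\end{lemma}

\begin{proofof}{Theorem~\ref{thm:general}}
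We may assume $M=M_q(\rho)<\infty$, so $\rho$ has mean $0$. Suppose a schedule on $(0,n]$ has weight $w$ for $\rho$. Taking $F=0$ gives a strategy from $0$ whose cost is always at most $(2w)^{1/q}M$.

By Lemma~\ref{lem:step}, the schedule without jumps has weight $n$. So $R^*\le eM$ for $q=\lceil\log2n\rceil$, and Lemma~\ref{lem:sign} applies.

For $q=q_d$, Lemma~\ref{lem:schedule} gives a strategy of cost at most $eM$, since $\log(2P^{166d})\le q_d$. If $eM\le P$, then $R^*\le eM$ by (c), and Lemma~\ref{lem:sign} applies again. Otherwise the bound $2d$ of \cite{BG81} is already less than $eM$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:step}}

Assume $v_t\ne0$, since otherwise there is nothing to prove. Condition $\rho$ on a line parallel to $v_t$, parametrized by the coefficient of $v_t$. The conditional density $\nu$ satisfies, for every $x$,
\[
1\ge\int\sqrt{\nu(x+s)\nu(x-s)}\,ds\ge\nu(x)\sqrt{50\pi}.
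\]
Hence $\nu\le1/11$. Let $f$ be the restriction of $F+\psi$ to the line. On this line, $\Val[F]$ equals
\[
Tf(x)=\min_{|c|\le3/2}\max\{f(x+c-1),f(x+c+1)\}.
\]
It suffices to show $\int Tf\,d\nu\le\int f\,d\nu$, and we may assume the right side is finite.

The convex function $f$ tends to $\infty$ at both ends, so it takes equal values at two points at distance $2$. After translating and subtracting a constant, $f(1)=f(-1)=0$. Let $\kappa\ge0$ be the smaller of the absolute values of the outer one-sided slopes of $f$ at $\pm1$.
\begin{itemize}
\item For $x\ge3/2$, the control $c=-3/2$ gives $Tf(x)\le f(x-1/2)\le f(x)-\kappa/2$. The case $x\le-3/2$ is symmetric.
\item For $|x|\le3/2$, the control $c=-x$ gives $Tf(x)\le0$. Here $f(x)\ge0$ if $|x|\ge1$. The two tangent lines show that $f(x)\ge-2\kappa$ if $|x|\le1$.
\end{itemize}
Therefore $\int(f-Tf)\,d\nu\ge\frac\kappa2\big(1-\frac3{11}\big)-2\kappa\cdot\frac2{11}=0$. \qed

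\subsection{Proof of Lemma~\ref{lem:density}}\label{sec:density}

Write $\|x\|_{L_p}=m^{-1/p}\|x\|_p$. For $p\ge2$ and $s\ge0$, let
\[
u_{p,s}(x)=\frac mp\,\big(\|x\|_{L_p}-s\big)_+^2.
\]
This is $m/p$ times the squared $L_p$ distance to a ball. Using the nearest point to $x$ for both $x+z$ and $x-z$, the $\sqrt{p-1}$-smoothness of $\ell_p$ gives
\begin{equation}\label{eq:second}
u_{p,s}(x+z)+u_{p,s}(x-z)-2u_{p,s}(x)\le2m\|z\|_\infty^2.
\end{equation}
Also, $u_{p,s}$ is a nondecreasing function of each $|x_j|$ and vanishes on $[-s,s]^m$. We need two facts.

\paragraph{Folding.}
Let $\nu$ be a density that is a nonincreasing function of each $|x_j|$. If $\nu(\|x\|_{L_p}\le t)\ge1/2$ and $s=te^\gamma$ with $\gamma>0$, then
\[
\nu([-s,s]^m)\ge\tfrac12\exp\big(-2me^{-\gamma p/2}\big).
\]
Indeed, put $k_j=\lfloor|x_j|/s\rfloor$. If $\|x\|_{L_p}\le t$, then $\sum_jk_j\le K:=me^{-\gamma p}$. The number of such patterns $(k_j)$ is at most
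\[
\big(e(1+m/K)\big)^K\le e^{K(2+\gamma p)}\le\exp\big(2me^{-\gamma p/2}\big).
\]
By monotonicity, no pattern is more likely than the zero pattern.

\paragraph{Tilting.}
If $U\ge0$ vanishes on a set of $\nu$-measure at least $\frac12e^{-\delta}$, then the probability measure $\nu'\propto e^{-U}\nu$ satisfies $\nu'(U\ge u)\le2e^{\delta-u}$.

\medskip
Let $\nu_i\propto\exp(-U_1-\dots-U_i)$, where $U_i=2^{-i}u_{4^i,s_i}$. With $\delta_i=2m\exp(-2^{i-1})$, the thresholds are defined by
\[
s_1=0,\quad t_1=\sqrt8,\quad s_{i+1}=t_i\exp(2^{-i}),\quad t_{i+1}=s_{i+1}+\sqrt{8^{i+1}(\delta_i+2)/m}.
\]
We claim that $\nu_i(\|x\|_{L_{4^i}}\le t_i)\ge1/2$. For $i=1$ this is Markov's inequality, since $U_1$ has mean $m/2$ under $\nu_1$. Given the claim for $i$, folding gives $\nu_i([-s_{i+1},s_{i+1}]^m)\ge\frac12e^{-\delta_i}$. Tilting with $u=\delta_i+2$ then gives the claim for $i+1$.

Stop at the first $k$ with $\delta_k\le2$. For $i<k$ we have $(t_{i+1}-s_{i+1})^2\le4\cdot8^{i+1}\exp(-2^{i-1})$, so $s:=s_{k+1}=O(1)$. Let $p=\max\{2,\log m\}$, and let $X$ have density proportional to $e^{-u_{p,s}}\nu_k$. By tilting, $\Pr[u_{p,s}(X)\ge u]\le2e^{2-u}$. Since
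\[
\|X\|_\infty\le e\|X\|_{L_p}\le e\Big(s+\sqrt{p\,u_{p,s}(X)/m}\Big),
\]
we get $(\mathbb E\|X\|_\infty^q)^{1/q}=O\big(1+\sqrt{q\log m/m}\big)$.

By \eqref{eq:second}, the negative log-density of $X$ has second differences at most $4m\|z\|_\infty^2$. So the density $\rho$ of $40\sqrt m\,X$ satisfies \eqref{eq:flat} and the required moment bound. \qed

\section{Prices from Duality}\label{sec:prices}

In this section we prove Lemma~\ref{lem:prices}. The dual solution gives seminorms that can only decrease slowly. The following potential lets us control their growth too.

\begin{lemma}\label{lem:potential}
There is a monotone function $\Psi\ge0$ on seminorms on $\R^d$, with $\Psi(0)=0$, such that:
\begin{enumerate}
\item[(i)] $\Psi(h+a\|\cdot\|)\le\Psi(h)+2d^3a$ for all $a\ge0$;
\item[(ii)] if $h\le h'$, then $h'(y)\le e\,d\,h(y)+e\big(\Psi(h')-\Psi(h)\big)\|y\|$ for all $y$.
\end{enumerate}
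\end{lemma}

\begin{proofof}{Lemma~\ref{lem:prices}}
For $\omega\in\{\pm1\}^t$, let $Y_t(\omega)$ be the state after step $t$ in the game of Section~\ref{sec:prelim}. It is an affine function of the controls, which range over a cube. By the minimax theorem, there are linear functionals $z_t(\omega)$ such that the numbers $a_t=\sum_\omega\|z_t(\omega)\|_*$ sum to at most $1$, and
\begin{equation}\label{eq:dual}
\sum_{t,\omega}\langle z_t(\omega),Y_t(\omega)\rangle\ge R^*\qquad\text{for every strategy.}
\end{equation}
For $\omega\in\{\pm1\}^t$, let $Z_t(\omega)$ be the sum of $z_s(\omega')$ over all $s>t$ and all $\omega'\in\{\pm1\}^s$ that extend $\omega$. Put
\[
h_t(y)=\sum_{\omega\in\{\pm1\}^t}|\langle Z_t(\omega),y\rangle|,\qquad S=\sum_{t=1}^nh_{t-1}(v_t).
\]
Then $h_n=0$, and $h_{t-1}\le h_t+a_t\|\cdot\|$ by the triangle inequality. Define
\[
\mu_t=(1+2d^3)a_t+h_{t-1}(v_t)+\big(\Psi(h_t)-\Psi(h_{t-1})\big)_++1/n.
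\]
By (i), the sequence $\Psi(h_t)$ decreases by at most $2d^3$ in total. It ends at $0$, so it also increases by at most $2d^3$ in total. Hence $\mu(0,n)\le P(1+S)$.

By John's theorem modulo the kernel of $h_t$, choose $g_t=|Q_t\cdot|$ with $g_t\le h_t\le\sqrt d\,g_t$. Property (a) is immediate.

\emph{Property (b).} Let $s<t$, and put $h'=h_t+(a_{s+1}+\dots+a_t)\|\cdot\|$. Then $h_s\le h'\le h_t+\mu(s,t)\|\cdot\|$. By (i), $\Psi(h')-\Psi(h_s)\le\mu(s,t)$. So (ii) gives $h_t\le h'\le ed\,h_s+e\mu(s,t)\|\cdot\|$. Thus (b) holds in both orders, with constant $ed^{3/2}\le P$.

\emph{Property (c).} Take the given strategy. Let $\widehat Y_t$ be its states right after the steps, and let $Y_t$ be the states produced by the same controls without the jumps.

The control in step $t$ after history $\omega$ has coefficient $\langle Z_{t-1}(\omega),v_t\rangle$ in \eqref{eq:dual}. Our controls satisfy $|c|\le3/2$, so each can be moved by $1/2$ against the sign of its coefficient. Hence
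\[
\sum_{t,\omega}\langle z_t(\omega),Y_t(\omega)\rangle\ge R^*+S/2.
\]
A jump at time $t$ with budget $\beta$ changes this sum by $\sum_\omega\langle Z_t(\omega),\delta(\omega)\rangle$, where $h_t(\delta(\omega))\le\sqrt d\,R\beta$ for all $\omega$. Take an Auerbach basis for $h_t$ modulo its kernel. It consists of at most $d$ vectors $e_i$ with $h_t(e_i)=1$, and every $\delta$ has coordinates bounded by $h_t(\delta)$. So the change is at most $d^{3/2}R\beta$ in absolute value.

All jumps together therefore change the sum by at most $d^{3/2}P\cdot P(1+S)/P^4\le(1+S)/2$. Since $\|\widehat Y_t\|\le R-1$, we get $R^*+S/2\le R-1+(1+S)/2$, and so $R^*\le R$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:potential}}

Let $\cB(h)$ be the set of linear functionals $\varphi$ with $|\varphi|\le h$. Put $\Delta_0(h)=1$ and
\[
\Delta_k(h)=\max\big\{|\det(\varphi_i(y_j))_{i,j\le k}|:\ \varphi_i\in\cB(h),\ \|y_j\|\le1\big\},
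\]
which is $0$ for $k>d$. Define
\[
G(h,\lambda)=\max_{k\ge0}\log\frac{\Delta_k(h)}{\lambda^k},\qquad\Psi(h)=\int_0^\infty G(h,\lambda)\,d\lambda.
\]
The integrand is nonnegative and monotone in $h$. It vanishes for large $\lambda$ and is $O(\log(1/\lambda))$ near $0$, so $\Psi$ is finite.

\emph{Proof of (i).} Let $h$ be a norm and $h'=h+\varepsilon\|\cdot\|$, so $\cB(h')=\cB(h)+\varepsilon\cB(\|\cdot\|)$. In an optimal matrix for $\Delta_k(h')$, remove the $\varepsilon$-part of one row at a time. Expanding along that row gives
\[
\Delta_k(h)\ge\Delta_k(h')-\varepsilon k^2\Delta_{k-1}(h').
\]
Put $\theta_k=\Delta_k(h')/\Delta_{k-1}(h')$ for $1\le k\le d$, and suppose $\varepsilon\le\min_k\theta_k/(2d^2)$. If $k\ge1$ attains the maximum in $G(h',\lambda)$, then $\lambda\le\theta_k$ and $G(h',\lambda)-G(h,\lambda)\le2\varepsilon k^2/\theta_k$. If $k=0$ attains it, the difference is $0$. Integrating over $\lambda$ gives $\Psi(h')-\Psi(h)\le2d^3\varepsilon$.

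Now let $h$ be any seminorm and $0<a_0<a$. For the norms $h+a'\|\cdot\|$ with $a'\in[a_0,a]$, the numbers $\theta_k$ are bounded away from $0$. Summing small increments gives $\Psi(h+a\|\cdot\|)\le\Psi(h+a_0\|\cdot\|)+2d^3a$. Letting $a_0\to0$ proves (i) by dominated convergence.

\emph{Proof of (ii).} Let $\|y\|=1$ and $\lambda_0=h'(y)/e-d\,h(y)$. It suffices to show $G(h',\lambda)\ge G(h,\lambda)+1$ for $0<\lambda\le\lambda_0$.

Let $k$ attain the maximum in $G(h,\lambda)$, with optimal matrix $N=(\varphi_i(y_j))$. Choose $\varphi\in\cB(h')$ with $\varphi(y)=h'(y)$. Let $b$ be the row $(\varphi(y_j))_j$ and $c$ the column $(\varphi_i(y))_i$.

If some entry of $bN^{-1}$ has absolute value at least $e$, replace the corresponding row of $N$ by $b$. Cramer's rule gives $\Delta_k(h')\ge e\Delta_k(h)$. Otherwise, border $N$ with $\varphi$ and $y$. This gives
\[
\Delta_{k+1}(h')\ge\Delta_k(h)\,|h'(y)-bN^{-1}c|\ge\Delta_k(h)\big(h'(y)-e\,d\,h(y)\big)\ge e\lambda\,\Delta_k(h).
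\]
In both cases $G$ increases by at least $1$. \qed

\section{Constructing the Schedule}\label{sec:schedule}

In this section we prove Lemma~\ref{lem:schedule}, with $q=q_d$ throughout. Let $\sigma_1(t)\ge\dots\ge\sigma_d(t)$ be the eigenvalues of $Q_t$, and set $\sigma_0(t)=\infty$ and $\sigma_{d+1}(t)=0$. By (b) and the Courant--Fischer theorem,
\begin{equation}\label{eq:eig}
\sigma_r(s)\le P\big(\sigma_r(t)+\mu(s,t)\big).
\end{equation}
We measure the length of an interval at level $r$ by the \emph{clock}
\[
\tau_r(I)=\sum_{t\in I}\min\{1,\ \mu_t/\sigma_r(t-1)\}.
\]
Thus $\tau_0(I)=0$, and $\tau_{d+1}(I)$ is the number of steps in $I$.

For $I=(a,b]$ and $t\in[a,b]$, let $\|x\|_{I,t}=\|x\|+g_t(x)/\mu(I)$. A positive continuous probability density $\rho$ is \emph{$\alpha$-flat on $I$} if
\[
\rho(y+x)\rho(y-x)\ge\rho(y)^2\exp\big(-\alpha^2\|x\|_{I,t}^2\big)\qquad\text{for all }x,y\text{ and all }t\in[a,b].
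\]
Flatness passes to subintervals and to larger $\alpha$. By (a), $\|v_t\|_{I,t-1}\le2$ for $t\in I$. So if $\alpha\le1/10$, Lemma~\ref{lem:step} shows that every step of $I$ has weight $1$ for $\rho$. Put
\[
\alpha_r=\frac1{10}-\frac{2(d+1-r)}P,\qquad w_r=P^{6+80(d+1-r)},\qquad\beta_r=\frac{4(d+1-r)}{P^5}.
\]

\begin{lemma}\label{lem:induction}
Let $0\le r\le d+1$. Every interval $I$ with $\tau_r(I)\le P^6$ has a schedule with budget at most $\beta_r\mu(I)$ that has weight $w_r$ for every density that is $\alpha_r$-flat on $I$.
\end{lemma}

The case $r=0$, $I=(0,n]$ proves Lemma~\ref{lem:schedule}, because $\alpha_0\ge1/20$, $w_0\le P^{166d}$ and $\beta_0\le P^{-4}$.

Call $J=(a,b]$ \emph{$r$-stable} if $\sigma_r(a)\ge P^4\mu(J)$. The main work is the induction step for stable intervals.

\begin{lemma}\label{lem:stable}
Let $0\le r\le d$, and suppose Lemma~\ref{lem:induction} holds for $r+1$. Then every $r$-stable interval $J$ has a schedule with budget at most $\beta_r\mu(J)$ that has weight $P^{68}w_{r+1}$ for every density that is $\alpha_r$-flat on $J$.
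\end{lemma}

\begin{proofof}{Lemma~\ref{lem:induction}}
We use downward induction on $r$. For $r=d+1$ there are at most $P^6$ steps, and we use no jumps.

Let $r\le d$. From the left end of $I$, repeatedly remove a maximal $r$-stable interval $(a,b]$, possibly empty, and then the single step $b+1$ if it lies in $I$. We claim that each such pair has $\tau_r((a,b+1])\ge1/(2P^5)$. This is clear if $\sigma_r(a)=0$. Otherwise, maximality gives $\mu(a,b+1)>\sigma_r(a)/P^4$, while \eqref{eq:eig} gives $\sigma_r(t)\le2P\sigma_r(a)$ for $t\in[a,b]$.

So there are at most $2P^{11}$ single steps and at most $2P^{11}+1$ stable intervals. Concatenate the single steps and the schedules from Lemma~\ref{lem:stable}. The weight is at most $(2P^{11}+1)P^{68}w_{r+1}+2P^{11}\le w_r$.
\end{proofof}

\subsection{Proof of Lemma~\ref{lem:stable}}

Write $J=(a,b]$, $\mu=\mu(J)$ and $w=w_{r+1}$.

\paragraph{The schedule.}
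Split $J$ greedily into \emph{segments} with $P^5\le\tau_{r+1}<P^5+1$, followed by a remainder with $\tau_{r+1}<P^5$. In each segment, choose the step $t$ that minimizes $\sigma_{r+1}(t-1)$, and call $k=t-1$ a \emph{cut}. Let $\bar\mu_k$ be the mass of that segment. The definition of the clock gives
\begin{equation}\label{eq:cut}
\sigma_{r+1}(k)\le\bar\mu_k/P^5.
\end{equation}

The cuts divide $J$ into \emph{children}. Each child has $\tau_{r+1}\le2(P^5+1)\le P^6$, so it has a schedule by the induction hypothesis.

For a child $K=(k',k]$ between two cuts, put $\bar\mu_K=\bar\mu_{k'}+\bar\mu_k$. Then $\bar\mu_K\ge\mu(K)$ and $\sum_K\bar\mu_K\le2\mu$. Call $K$ \emph{closed} if $\bar\mu_K\le\mu/P^{43}$. All other children are \emph{open}, and there are at most $2P^{43}+2$ of them. A \emph{run} is a maximal sequence of consecutive closed children.

Concatenate the schedules of the children, and insert the following jumps:
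\begin{itemize}
\item a jump before each run and a jump after each closed child, with budget $2\bar\mu_k/P^5$ if it is at the cut $k$;
\item a final jump at time $b$, with budget $2\mu/P^5$.
\end{itemize}
Each cut receives at most one new jump. So the total budget is at most $(\beta_{r+1}+4/P^5)\mu=\beta_r\mu$.

Now fix a density $\rho$ that is $\alpha_r$-flat on $J$. We may assume $M_q(\rho)<\infty$.

\paragraph{Cheap and expensive directions.}
Let $W$ be the span of the top $r$ eigenvectors of $Q_a$. On $W$ we use the Euclidean norm $|\ell|_W=g_a(\ell)$, with inner product $\langle\cdot,\cdot\rangle_W$. Stability gives
\begin{equation}\label{eq:W}
|\ell|\le|\ell|_W/(P^4\mu)\qquad(\ell\in W).
\end{equation}
For a cut $k$, let $V_k$ be the span of the bottom $d-r$ eigenvectors of $Q_k$. By \eqref{eq:cut},
\begin{equation}\label{eq:V}
g_k(x)\le\bar\mu_k|x|/P^5\qquad(x\in V_k).
\end{equation}
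For $\ell\in W$, (b) and \eqref{eq:W} give $|\ell|_W\le Pg_k(\ell)+|\ell|_W/P^3$, and hence $|\ell|_W\le2Pg_k(\ell)$. Together with \eqref{eq:W} and \eqref{eq:V}, this shows $V_k\cap W=\{0\}$. So every $x$ splits as $x=\pi_kx+\ell_kx$, with $\pi_kx\in V_k$ and $\ell_kx\in W$. Moreover,
\[
|\ell_kx|_W\le2Pg_k(x-\pi_kx)\le2P\Big(g_k(x)+\frac{\bar\mu_k}{P^5}\big(|x|+|\ell_kx|\big)\Big).
\]
By \eqref{eq:W}, the term with $|\ell_kx|$ is at most half of the left side. Absorbing it and applying (b), we obtain
\begin{equation}\label{eq:leak}
|\ell_kx|_W\le8P^2\big(g_t(x)+\mu'|x|\big)\qquad\text{for }t\in[a,b]\text{ and }\mu'\ge\max\{\bar\mu_k,\mu(k,t)\}.
\end{equation}
Taking $\mu'=\mu$ and using \eqref{eq:W} gives
\begin{equation}\label{eq:tiny}
\|\ell_kx\|\le\|x\|_{J,t}/P\qquad(t\in[a,b]).
\end{equation}

\paragraph{The accumulated leak.}
Let $\Theta=\mu/P^6$. For $t\in[a,b]$, define
\[
\cL(t)=\Big\{L\in W:\ |L|_W^2\le\frac{\Theta^2}{2\mu}\sum_K\bar\mu_K\Big\},
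\]
where the sum is over the closed children that end by time $t$. Every $L\in\cL(t)$ has $|L|_W\le\Theta$, and so $\|L\|\le1/P$.

Every play on a child has cost at least $1$, and $(1+1/P)^q\le2$. Hence
\begin{equation}\label{eq:shift}
\text{translating a play on a child by $L\in\cL(t)$ at most doubles cost}^q.
\end{equation}

Consider a run from the cut $k_0$ to the cut $k_1$, including its first and last jumps. Let $\nu_y$ be $\rho$ conditioned on $y+V_{k_0}$, and let $y^*$ be the mean of $\nu_y$. For almost every $y$ these are defined and $M_q(\nu_y)<\infty$. The next claim is the key point: its bound does not depend on the number of children in the run.

\begin{claim}\label{clm:run}
For almost every $y$ and every $L\in\cL(k_0)$, the player can start the run at $y+L$ and finish it in $y^*+\cL(k_1)$, with
\[
\text{cost}^q\le\psi(y)+8P^{22}w\,M_q(\nu_y)^q.
\]
\end{claim}

\begin{proof}
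Put $M=M_q(\nu_y)$ and $R^q=4P^{22}wM^q$, so that $1+\|y^*\|\le M\le R$. The first jump is $y^*-y\in V_{k_0}$. By \eqref{eq:V}, its charge is at most $\max\{\|y\|,M\}$.

Now let $K=(k',k]$ be a child in the run, and suppose it starts at $y^*+L$ with $L\in\cL(k')$. We show that after $K$ and the jump that follows it, the player can be in $y^*+\cL(k)$.

\emph{A density for the child.} Let $s=P^4\bar\mu_K$, and define a probability density by
\[
\rho'(y^*+x)\propto\rho(y^*+\pi_{k_0}x)\,\exp\big(-|\ell_kx|_W^2/(2s^2)\big).
\]
This is the law of $Y-\ell_k(Y-y^*)+\Gamma$, where $Y\sim\nu_y$ and $\Gamma$ is an independent centered Gaussian on $W$ with variance $s^2$ in each direction. In particular, its mean is $y^*$.

By \eqref{eq:tiny} with $t=k_0$ and by \eqref{eq:V}, we have $\|\ell_k(Y-y^*)\|\le2\|Y-y^*\|/P$. By \eqref{eq:W}, $(\mathbb E\|\Gamma\|^q)^{1/q}\le\sqrt{d(d+q)}\,\bar\mu_K/\mu\le1/P$. Therefore
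\[
M_q(\rho')^q\le(1+5/P)^qM^q\le2M^q.
\]

Next let $t\in[k',k]$. By \eqref{eq:V} and \eqref{eq:tiny} for the first bound, and by \eqref{eq:leak} with $\mu'=\bar\mu_K$ for the second,
\[
\|\pi_{k_0}x\|_{J,k_0}\le(1+2/P)\|x\|_{K,t},\qquad|\ell_kx|_W/s\le(8/P^2)\|x\|_{K,t}.
\]
Since $\alpha_r(1+2/P)+8/P^2\le\alpha_{r+1}$, the density $\rho'$ is $\alpha_{r+1}$-flat on $K$. So the schedule of $K$ has weight $w$ for $\rho'$.

\emph{Steering the leak.} Let $\Lambda=P^{11}$. Let $u=L/|L|_W$, or $u=0$ if $L=0$. Apply \eqref{eq:weight} and Jensen's inequality to $\rho'$ and the convex function
\[
F'(y^*+x)=w\,M_q(\rho')^q\,\big|\ell_kx/s+\Lambda u\big|_W^2 .
\]
Its integral is $wM_q(\rho')^q(r+\Lambda^2|u|_W^2)$. We obtain a strategy for $K$ started at $y^*$ with the following property. For every play, with final state $y^*+x$ and $\ell=\ell_kx$,
\[
\big|\ell/s+\Lambda u\big|_W^2+\frac{\text{cost}^q}{wM_q(\rho')^q}\le d+2+\Lambda^2|u|_W^2.
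\]
Both terms on the left are nonnegative, so
\[
\text{cost}\le R,\qquad|\ell|_W\le3\Lambda s,\qquad\langle\ell,u\rangle_W\le(d+2)s/(2\Lambda).
\]
Using $\bar\mu_K\le\mu/P^{43}$, we get
\[
|L+\ell|_W^2-|L|_W^2\le\frac{(d+2)s\Theta}{\Lambda}+9\Lambda^2s^2\le\frac{(d+2)+9}{P}\cdot\frac{\Theta^2\bar\mu_K}{\mu}\le\frac{\Theta^2\bar\mu_K}{2\mu}.
\]
Thus $L+\ell\in\cL(k)$.

The player uses this strategy translated by $L$, and then jumps by $-\pi_kx$. The new state is $y^*+L+\ell$, as required. Since $|\ell|_W\le2\Theta$, we have $|\ell|\le1$, and so
\[
|\pi_kx|\le\|y^*+x\|+\|y^*\|+1\le2R.
\]
By \eqref{eq:V}, the charge of this jump is at most $R$.

Over the whole run, every charge is at most $\max\{\|y\|,R\}$, and every state $y'$ reached has $1+\|y'\|\le R+1/P$. So $\text{cost}^q\le\psi(y)+2R^q$.
\end{proof}

\paragraph{Adding up the weights.}
Call each open child and each run a \emph{stage}. Let $a=t_0<\dots<t_N=b$ be the boundaries of the stages, so $N\le4P^{43}+5$. Fix a convex $F\ge0$. Let $H_j=\Val_{\cS_j}[F]$, where $\cS_j$ is the part of the schedule after the first $j$ stages. Define
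\[
F_j(y)=\max_{L\in\cL(t_j)}H_j(y+L).
\]
Each $F_j$ is finite, nonnegative and convex. Since $\cL(a)=\{0\}$, the function $F_0$ is the value of the whole schedule. We bound the integrals of the $F_j$ from last to first.

\begin{itemize}
\item \emph{The final jump.} From $y+L$, the player jumps by $-L$. By (b) and \eqref{eq:W}, $g_b(L)\le2P\Theta=2\mu/P^5$, so the charge is at most $1$. Hence $F_N\le F+\psi$.

\item \emph{Stage $j$ is an open child $K$.} Here $\cL(t_{j-1})=\cL(t_j)$. From $y+L$, the player uses a strategy for $y$, translated by $L$. By \eqref{eq:shift}, $F_{j-1}\le2\Val_K[F_j/2]$. The induction hypothesis gives
\[
\int F_{j-1}\,d\rho\le\int F_j\,d\rho+2wM_q(\rho)^q.
\]

\item \emph{Stage $j$ is a run.} Claim~\ref{clm:run} gives $F_{j-1}(y)\le F_j(y^*)+\psi(y)+8P^{22}wM_q(\nu_y)^q$ for almost every $y$. By Jensen's inequality, $F_j(y^*)\le\int F_j\,d\nu_y$. Averaging $\nu_y$ over $y\sim\rho$ gives back $\rho$, so
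\[
\int F_{j-1}\,d\rho\le\int F_j\,d\rho+(1+8P^{22}w)M_q(\rho)^q.
\]
\end{itemize}

The total weight is at most $1+(4P^{43}+5)\cdot9P^{22}w\le P^{68}w$. This proves Lemma~\ref{lem:stable}. \qed

\end{document}
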